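\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\re}{\operatorname{Re}}
\begin{document}

\title[Hardy's Principle and Large Deviations without Positivity]{Hardy's Uncertainty Principle, Convexity and Large Deviations without Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the large deviation asymptotics of Varadhan and of Freidlin and Wentzell hold, in local $L^2$ norms, for solutions of parabolic equations with arbitrary real, complex or vector valued data. The coefficients may depend on time, and measurable lower order terms are allowed up to a size which is optimal for systems. This gives local versions of Hardy's uncertainty principle, with the exact constant, on every Riemannian manifold. The proofs use log-convexity in place of the maximum principle and of complex analysis.
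\end{abstract}
\maketitle

\section{Introduction}

This paper is about the following question: can cancellations make a solution of a parabolic equation smaller, at an exponential scale, than the fundamental solution predicts?

The model answer is Hardy's uncertainty principle \cite{Hardy}. In terms of the heat equation it reads as follows.

\emph{The only caloric function in $\Rn\times(0,T]$ with initial data in $L^2(\Rn)$ which is $O(e^{-|x|^2/4T})$ at time $T$ is zero.}

Escauriaza, Kenig, Ponce and Vega found a proof of its $L^2$ version by log-convexity. It applies to solutions in $C([0,T],L^2(\Rn))\cap L^2([0,T],H^1(\Rn))$ of
\begin{equation}\label{E:heat}
\partial_tu=\Delta u+V(x,t)u,\quad V\in L^\infty(\Rn\times[0,T]),
\end{equation}
and gives the following \cite[Theorem 1]{ekpv16}.

\emph{If $R>0$ and $e^{T|x|^2/4(T^2+R^2)}u(T)$ is in $L^2(\Rn)$, then $e^{t|x|^2/4(t^2+R^2)}u(t)$ is bounded in $L^2(\Rn)$ for $0\le t\le T$. If $e^{|x|^2/4T}u(T)$ is in $L^2(\Rn)$, then $u\equiv0$.}

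This theorem uses the Euclidean structure and requires decay in all directions. Exact thresholds are also known for quadratic evolutions \cite{cgm}. The unique continuation theorems which are local, or which allow variable principal coefficients, do not identify an optimal constant; see \cite{ef,ekpv06,ng,wz,fswzz}.

For \emph{positive} solutions the optimal constant is known in every geometry. Varadhan's formula \cite{va}, extended in \cite{no,hr}, says that at distance $d$ from the support of its data a positive solution has size $e^{-(d^2+o(1))/4t}$ as $t\to0^+$. For equations with small diffusion, the theory of Freidlin and Wentzell \cite{fw,ei} replaces $d^2/4t$ by a minimal action. The upper bounds extend to all solutions by energy estimates \cite{da}. The lower bounds rest on probability, on the Harnack inequality or on the maximum principle. Splitting a real solution into two positive ones, as in \cite{sc}, helps only where one of them dominates. Moreover, Laurent and L\'eautaud \cite{ll1,ll2} showed that the geometric constants which govern the observability of positive solutions can fail when one asks for estimates uniform over all solutions.

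We show that for each individual datum the lower bounds hold without positivity. Let $a(x,t)$ be a real symmetric and uniformly positive definite matrix, $b(x,t)$ a real vector field and $c(x,t)$ a real function. We assume that they are in $C_b^\infty(\Rn\times[0,T])$, that is, smooth and bounded with all their derivatives. For $h>0$, set
\[
P_h=h\partial_t-h^2\nabla\cdot(a\nabla)+hb\cdot\nabla-c,
\]
and let
\[
H(x,t,p)=ap\cdot p+b\cdot p+c,\quad L(x,t,v)=\tfrac14a^{-1}(v-b)\cdot(v-b)-c
\]
be the corresponding Hamiltonian and Lagrangian.

\begin{theorem}\label{T:1}
Let $f\ne0$ be in $L^2(\Rn,\mathbb C^m)$, let $K$ be its support and let $S_0$ in $C_b^\infty(\Rn)$ be real. Suppose that $u_h$ in $C([0,T],L^2(\Rn))\cap L^2([0,T],H^1(\Rn))$ satisfies $u_h(0)=e^{-S_0/h}f$ and
\begin{equation}\label{E:ineq}
|P_hu_h|\le\e_h\sqrt h\left(|u_h|+h|\nabla u_h|\right),\quad\text{with}\ \lim_{h\to0^+}\e_h=0.
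\end{equation}
Define
\begin{equation}\label{E:action}
S(x,t)=\inf\Big\{S_0(\gamma(0))+\int_0^tL(\gamma,s,\dot\gamma)\,ds:\ \gamma(0)\in K,\ \gamma(t)=x\Big\}.
\end{equation}
Then, for $0<t\le T$ and every nonempty bounded open set $\omega\subset\Rn$,
\begin{equation}\label{E:ldp}
\lim_{h\to0^+}h\log\|u_h(t)\|_{L^2(\omega)}=-\inf_{x\in\omega}S(x,t).
\end{equation}
\end{theorem}

Thus the exponential size of $u_h$ depends on $f$ only through its support, however $f$ oscillates or vanishes near $\partial K$. There is no restriction on $T$, on $K$ or on conjugate points. Theorem \ref{T:1} is an uncertainty principle with an exact constant: if $\|u_h(t)\|_{L^2(\omega)}\le e^{-\alpha/h}$ along one sequence $h\to0^+$, then $f$ vanishes on the set of points from which $\omega$ can be reached at a cost less than $\alpha$.

The size of the perturbation in \eqref{E:ineq} is optimal for systems, as an example in the spirit of \cite{me} shows. Take $n=1$, $m=2$, $P_h=h\partial_t-h^2\partial_x^2$ and any $\e>0$. Put $\tau=\sqrt h/\e$ and $\xi_j=\e\sqrt{j\tau}$, and let $\mathbf e_0,\mathbf e_1,\mathbf e_2,\dots$ alternate between the two standard basis vectors of $\mathbb C^2$. For $j\tau\le t\le(j+1)\tau$, set $\alpha=\frac\pi2(t/\tau-j)$ and
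\begin{equation}\label{E:example}
u_h=(1+x^2)^{-\frac12}e^{-\e^2t^2/2h}\left(\cos\alpha\,e^{i\xi_jx/h}\mathbf e_j+\sin\alpha\,e^{i\xi_{j+1}x/h}\mathbf e_{j+1}\right).
\end{equation}
On this interval $\xi_j^2$ and $\xi_{j+1}^2$ differ from $\e^2t$ by at most $\e\sqrt h$, and $h\alpha'=\frac\pi2\e\sqrt h$. Hence $|P_hu_h|\le3\e\sqrt h\,|u_h|$ for small $h$. The data do not depend on $h$ and $S\equiv0$, but the limit in \eqref{E:ldp} is $-\e^2t^2/2$.

The method is local. Let $\mathcal M$ be a smooth connected manifold without boundary, and let $g(t)$, $0\le t\le T$, be Riemannian metrics on $\mathcal M$ which are locally Lipschitz in $(x,t)$. Assume that $g(0)$ is smooth and write $d$ for its distance. We consider sections $u$ of a Hermitian vector bundle which lie in $C([0,T],L^2_{\rm loc})\cap L^2([0,T],H^1_{\rm loc})$ and satisfy, in local coordinates and frames,
\begin{equation}\label{E:manifold}
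|\partial_tu-\partial_i(g^{ij}(x,t)\partial_ju)|\le C(x)\left(|u|+|\nabla u|\right),
\end{equation}
with $C(x)$ locally bounded. We do not assume completeness, and no boundary or growth condition is imposed.

\begin{theorem}\label{T:2}
Let $u$ be as above and let $K$ be the support of $u(0)$. Let $\omega\subset\mathcal M$ be open and nonempty, and let $R>0$ be such that $\{x:d(x,\omega)\le R\}$ is compact. If $d(\omega,K)<R$, then
\begin{equation}\label{E:varadhan}
\lim_{t\to0^+}4t\log\|u(t)\|_{L^2(\omega)}=-d(\omega,K)^2.
\end{equation}
In particular, if $\|u(t)\|_{L^2(\omega)}=O(e^{-R^2/4t})$ along one sequence $t\to0^+$, then $u(0)=0$ on $\{x:d(x,\omega)<R\}$.
\end{theorem}

The last statement is a parabolic counterpart of Tataru's unique continuation theorem for waves in optimal time \cite{ta}. For time independent operators the two problems are related by transmutation. Tataru's theorem requires coefficients analytic in time, and the underlying local uniqueness fails for smooth time dependent potentials \cite{ab}. In Theorem \ref{T:2} bounded measurable ones are allowed.

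For \eqref{E:heat} we obtain Hardy's constant in a single direction.

\begin{theorem}\label{T:3}
Let $u\not\equiv0$ in $C([0,T],L^2(\Rn))\cap L^2([0,T],H^1(\Rn))$ solve \eqref{E:heat} and let $\mathbf e$ be a unit vector. Assume one of the following:
\begin{enumerate}
\item[(i)] $e^{k(x\cdot\mathbf e)_+^2}u(0)$ is in $L^2(\Rn)$ for all $k>0$;
\item[(ii)] $e^{k|x|^2}u(T)$ is in $L^2(\Rn)$ for all $k<1/4T$.
\end{enumerate}
Then, for every $\e>0$,
\[
\liminf_{R\to+\infty}R^{-2}\log\|u(T)\|_{L^2(B_{\e R}(R\mathbf e))}\ge-\frac1{4T}.
\]
\end{theorem}

For instance, suppose that $u(0)$ vanishes on a half-space $\{x\cdot\mathbf e>s\}$ and that $e^{k|x|^2}u(T)$ is square integrable in an arbitrarily narrow cone around $\mathbf e$. If $k>1/4T$, then $u\equiv0$. Compactly supported data show that $1/4T$ cannot be lowered.

When $n=1$ and the equation is the free one, these facts follow from complex analysis. The limits of $h\log|u_h|$ are subharmonic in the complex $x$-plane, and one applies Hopf's lemma at the edge of $K$. Our main step, Lemma \ref{L:3}, is a real variable substitute for that argument. We use weights whose slope changes by a small amount over a very short time. The resulting convexity inequalities telescope, and they carry a lower bound from zero momentum to the momentum with which a minimizer leaves $K$. A second use of convexity transports the bound along the minimizer.

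Several ingredients come from earlier work. The computation in Lemma \ref{L:1} adapts those in \cite{an} and \cite[Lemma 2]{ekpv10}. Improving a weight by repeated use of convexity is the strategy of \cite{ekpv10,ekpv16}, and the study of exact decay rates through commutators goes back to \cite{fh}. For stationary Schr\"odinger operators, lower bounds along minimal geodesics and reverse Agmon estimates were obtained from Carleman inequalities in \cite{dm,tw}.

Our results concern the exponential rate only. They do not give prefactors, and so they do not contain the end-point case of \cite{ekpv16}. We do not know whether \eqref{E:ineq} is optimal for real scalar equations, and we have not looked for the least regularity of $a$, $b$, $c$ and $g(0)$.

Below, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2(\Rn,\mathbb C^m)$, $C$ denotes constants independent of $h$, and $H^{2,1}$ is the space of functions with two space derivatives and one time derivative in $L^2$. Section \ref{S:lemmas} contains four lemmas. Theorem \ref{T:1} is proved in Section \ref{S:proof1}, and Theorems \ref{T:2} and \ref{T:3} in Section \ref{S:proof2}.

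\section{Some Lemmas}\label{S:lemmas}

In this section $h$ runs through a fixed sequence tending to zero. We allow the matrix $a$ in $P_h$ to be replaced by real symmetric matrices $a_h$ which are Lipschitz in $(x,t)$, uniformly in $h$, and satisfy $\|a_h-a\|_{L^\infty}=o(\sqrt h)$. The functions $H$ and $L$ are always defined with $a$.

To a smooth real weight $\psi(x,t)$ we associate
\[
W=H_p(x,t,\nabla\psi)=2a\nabla\psi+b,\quad q=\partial_t\psi+H(x,t,\nabla\psi),\quad\dot q=\partial_tq+W\cdot\nabla q,
\]
and the operators
\[
\mathcal X=\partial_t+W\cdot\nabla+\tfrac12\nabla\cdot W,\quad\mathcal S=h^2\nabla\cdot(a_h\nabla)+q.
\]
Then
\begin{multline*}
e^{\psi/h}P_he^{-\psi/h}=h\mathcal X-\mathcal S+2h(a_h-a)\nabla\psi\cdot\nabla\\
-(a_h-a)\nabla\psi\cdot\nabla\psi+h\left[\nabla\cdot\left(a_h\nabla\psi-\tfrac12W\right)\right].
\end{multline*}
Therefore, on a set where \eqref{E:ineq} holds and $\psi$ has bounded derivatives, $v=e^{\psi/h}u_h$ satisfies
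\begin{equation}\label{E:conj}
|h\mathcal Xv-\mathcal Sv|\le o(\sqrt h)\left(|v|+h|\nabla v|\right).
\end{equation}

\begin{lemma}\label{L:1}
Let $Z\subset\Rn\times[0,T]$ be closed, let $\psi$ be smooth with bounded derivatives near $Z$, and assume that for some $\sigma\ge0$
\begin{equation}\label{E:sigma}
q\le\sigma\quad\text{and}\quad\dot q\ge-\sigma\quad\text{on}\ Z.
\end{equation}
Let $\mu>0$ and $J_h=[t_h,t^*]\subset[0,T]$. Let $w=w_h$ in $H^{2,1}(\Rn\times J_h)$ be supported in $Z$, with $\|w(t_h)\|\le e^{C/h}$ and
\[
|h\mathcal Xw-\mathcal Sw|\le o(\sqrt h)\left(|w|+h|\nabla w|\right)+E_h,\quad\|E_h\|_{L^2(\Rn\times J_h)}=o\big(\sqrt h\,e^{-\mu/h}\big).
\]
Set $\Lambda_h(t)=\frac h2\log\left(\|w(t)\|^2+e^{-2\mu/h}\right)$. Then there are convex functions $\Theta_h$ such that
\begin{equation}\label{E:convex}
\Lambda_h(t)=2\sigma t+\Theta_h(e^{\kappa t})+o(1),\quad\text{uniformly on}\ J_h.
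\end{equation}
The constant $\kappa\ge1$ depends only on $n$, on the ellipticity and Lipschitz bounds for $a_h$ and on a bound for $|W|+|\nabla W|+|\nabla^2W|$ on $Z$.

If in addition $q\equiv0$ and $h\|\nabla w(t_h)\|=o(\|w(t_h)\|)$, then $\Lambda_h(t^*)\ge\Lambda_h(t_h)-o(1)$.
\end{lemma}

\begin{proof}
Write $F=h\mathcal Xw-\mathcal Sw$ and
\begin{gather*}
I=\|w\|^2+e^{-2\mu/h},\quad D=(\mathcal Sw,w),\quad N=D/I,\\
G=h^2(a_h\nabla w,\nabla w)/I,\quad\beta=\|F\|^2/(hI).
\end{gather*}
By \eqref{E:sigma}, $N\le\sigma-G$. Since $\mathcal X-\partial_t$ is skew-symmetric,
\begin{equation}\label{E:first}
hI'=2D+2\re(F,w),\quad\text{and so}\quad|\Lambda_h'-N|\le\sqrt{h\beta}\le h+\beta.
\end{equation}
The hypothesis on $F$ gives $\int_{J_h}\beta\le o(1)\big(1+\int_{J_h}G\big)$. Integrate $\Lambda_h'\le\sigma-G+h+\beta$ over $J_h$ and use that $\Lambda_h\ge-\mu$ and $\Lambda_h(t_h)\le C$. This yields
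\begin{equation}\label{E:beta}
\int_{J_h}G\,dt=O(1),\quad\int_{J_h}\beta\,dt=o(1).
\end{equation}

Integration by parts shows, for smooth $w$ and then by density, that $D$ is absolutely continuous and
\[
D'=2\re(\mathcal Sw,\mathcal Xw)+(\dot qw,w)+\mathcal R,
\]
where
\begin{multline*}
\mathcal R=h^2\re\int\left(2a_h^{ik}\partial_kW^j-\partial_ta_h^{ij}-W\cdot\nabla a_h^{ij}\right)\partial_iw\cdot\partial_j\overline w\,dx\\
+h^2\re\int a_h^{ij}\,\partial_j(\nabla\cdot W)\,\partial_iw\cdot\overline w\,dx.
\end{multline*}
Thus $|\mathcal R|\le\kappa(G+h^2)I$, with $\kappa$ as in the statement. Moreover,
\begin{align*}
2\re(\mathcal Sw,h\mathcal Xw)&=2\|\mathcal Sw+\tfrac12F\|^2-\tfrac12\|F\|^2,\\
hI'D&=2\left(\re(\mathcal Sw+\tfrac12F,w)\right)^2-\tfrac12\left(\re(F,w)\right)^2\le2\|\mathcal Sw+\tfrac12F\|^2I.
\end{align*}
It follows that $N'\ge-\sigma-\kappa(G+h^2)-\beta$. Because $G\le\sigma-N$ and $\kappa\ge1$,
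\[
(N-2\sigma)'\ge\kappa(N-2\sigma)-\beta-\kappa h^2.
\]
Hence
\[
Y(t)=e^{-\kappa t}(N(t)-2\sigma)+\int_{t_h}^te^{-\kappa s}\left(\beta+\kappa h^2\right)ds
\]
is nondecreasing. From \eqref{E:first} and \eqref{E:beta},
\[
\Lambda_h(t)=\Lambda_h(t_h)+2\sigma(t-t_h)+\int_{t_h}^te^{\kappa s}Y(s)\,ds+o(1),
\]
and the integral is a convex function of $e^{\kappa t}$. This is \eqref{E:convex}. Under the additional hypotheses we may take $\sigma=0$, and then $Y\ge Y(t_h)=-e^{-\kappa t_h}G(t_h)=-o(1)$.
\end{proof}

From now on $U$ is a relatively open subset of $\Rn\times(0,T]$, and the functions $u_h$ are in $H^{2,1}_{\rm loc}(U)$ and satisfy \eqref{E:ineq} in $U$. Given a continuous function $S$ on $U$, we write $u_h\preceq e^{-S/h}$ when
\[
\sup_t\|\mathbf 1_Z\,e^{S/h}u_h(t)\|\le e^{o(1/h)}\quad\text{for every compact set}\ Z\subset U.
\]
We measure the actual size of $u_h$ by
\[
\phi(x,t)=\lim_{r\to0^+}\liminf_{h\to0}\left(-h\log\|u_h(t)\|_{L^2(B_r(x))}\right).
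\]
This function is lower semicontinuous in $x$, and $S\le\phi\le+\infty$ when $u_h\preceq e^{-S/h}$. If $\psi$ is continuous and $B$ is an open ball with $\overline B\times\{t\}\subset U$, the definition and a finite covering of $\overline B$ give
\begin{equation}\label{E:laplace}
\sup_B\,(\psi-\phi)(\cdot,t)\le\limsup_{h\to0}h\log\|e^{\psi/h}u_h(t)\|_{L^2(B)}\le\max_{\overline B}\,(\psi-\phi)(\cdot,t).
\end{equation}

\begin{lemma}\label{L:2}
Assume that $u_h\preceq e^{-S/h}$. Let $z(t)$ be a smooth curve with
\[
Z=\{(x,t):t_0\le t\le t_1,\ |x-z(t)|\le r\}\subset U.
\]
Let $\psi$ be smooth near $Z$ and satisfy \eqref{E:sigma}. Suppose that $\mu>0$ and that $\psi+\mu<S$ at the points of $Z$ where $|x-z(t)|\ge r/2$. Set
\[
\Gamma(t)=\max\Big\{-\mu,\ \max_{|x-z(t)|\le r}(\psi-\phi)(x,t)\Big\}.
\]
Then $\Gamma(t)-2\sigma t$ is a convex function of $e^{\kappa t}$ on $[t_0,t_1]$, with $\kappa$ as in Lemma \ref{L:1}.
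\end{lemma}

\begin{proof}
Let $Z'$ be the part of $Z$ where $|x-z(t)|\ge r/2$, and let $v=e^{\psi/h}u_h$. Choose $\eta>0$ and a real $\zeta$ in $C_0^\infty(U)$, equal to one on $Z'$, such that $\psi$ is smooth and $\psi+\mu+2\eta\le S$ near the support of $\zeta$. Pair $h\mathcal Xv-\mathcal Sv$ with $\zeta^2v$, integrate in time and use \eqref{E:conj}. The boundary term at $t=T$ has a favorable sign, and we get Caccioppoli's inequality
\[
h\|\zeta\nabla v\|_{L^2(U)}\le C\|v\|_{L^2(\operatorname{supp}\zeta)}.
\]
The right hand side is $O(e^{-(\mu+\eta)/h})$.

Take $\chi$ in $C_0^\infty(B_r(0))$ with $0\le\chi\le1$ and $\chi=1$ on $B_{r/2}(0)$, and put $w=\chi(x-z(t))v$. By \eqref{E:conj}, Lemma \ref{L:1} applies to $w$ on $[t_0,t_1]$, with $E_h=C\mathbf 1_{Z'}(|v|+h|\nabla v|)$. Since $\psi-\phi<-\mu$ on $Z'$, \eqref{E:laplace} shows that $\limsup_h\Lambda_h(t)=\Gamma(t)$. The lemma follows from \eqref{E:convex}, because a finite pointwise upper limit of convex functions is convex.
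\end{proof}

In the next lemma the upper bound for $u_h$ has a corner at a point $y$ at time zero. The only lower bound that we assume is
\begin{equation}\label{E:alive}
\begin{gathered}
\text{there are points}\ (x_j,t_j)\ \text{with}\ t_j\to0^+,\ |x_j-y|=O(t_j)\\
\text{and}\ \phi(x_j,t_j)\le-c(y,0)\,t_j+o(t_j).
\end{gathered}
\end{equation}
Since $c(y,0)=H(y,0,0)$, this says that $u_h$ has the expected size at zero momentum.

\begin{lemma}\label{L:3}
Let $y$ and $p$ be in $\Rn$ and let $U$ contain $B_{r_1}(y)\times(0,r_1)$ for some $0<r_1\le1$. Assume \eqref{E:alive}, and that $u_h\preceq e^{-S/h}$, where
\begin{equation}\label{E:corner}
S(x,t)\ge\left(p\cdot(x-y)-C_1|x-y|^2\right)_+-C_1t
\end{equation}
on that cylinder. Set $\rho(x)=p\cdot(x-y)-(C_1+1)|x-y|^2$. Then
\[
\limsup_{(x,t)\to(y,0^+)}\frac{\rho(x)-\phi(x,t)}t\ge H(y,0,p).
\]
\end{lemma}

\begin{proof}
For $0<\theta\le1$, \eqref{E:corner} gives
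\begin{equation}\label{E:loc}
\theta\rho-\phi\le\theta\rho-S\le C_1t-\theta|x-y|^2.
\end{equation}
Define the convex polynomial $\mathcal H(\theta)=H(y,0,\theta p)$ and
\[
\lambda(\theta)=\limsup_{(x,t)\to(y,0^+)}\frac{\theta\rho(x)-\phi(x,t)}t,\quad\Phi_r(\theta,t)=\max_{|x-y|\le r}\left(\theta\rho(x)-\phi(x,t)\right).
\]
By \eqref{E:alive} and \eqref{E:loc}, for every $0<r<r_1$,
\begin{equation}\label{E:lambda}
\mathcal H(0)-C\theta\le\lambda(\theta)\le C_1,\quad\lambda(\theta)=\limsup_{t\to0^+}\Phi_r(\theta,t)/t.
\end{equation}
We must show that $\lambda(1)\ge\mathcal H(1)$. This will follow from
\begin{equation}\label{E:step}
\lambda(\theta+s)-\lambda(\theta)\ge s\,\mathcal H'(\theta-s),\quad\text{when}\ 0<s<\theta\le1-s.
\end{equation}

Fix such $s$ and $\theta$, and let $0<2\e<r<r_1$. On $\overline{B_r(y)}\times(0,2\e]$ consider the weight $\psi=\vartheta(t)\rho(x)-\ell(t)$, where
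\[
\vartheta(t)=\theta+\frac s\e\,(t-\e),\quad\ell(t)=\frac s\e\,\mathcal H'(\theta-s)\,(t-\e)^2.
\]
The constants below do not depend on $\e$ or $r$. As $\theta-s\le\vartheta\le1$, the field $W=2\vartheta a\nabla\rho+b$ and its space derivatives are bounded. Hence $\kappa$ does not depend on $\e$ or $r$ either. We have
\begin{align*}
q&=\frac s\e\,\rho+H(x,t,\vartheta\nabla\rho)-\ell',\\
\dot q&=\frac{2s}\e\left[H_p(x,t,\vartheta\nabla\rho)\cdot\nabla\rho-\mathcal H'(\theta-s)\right]+O(1).
\end{align*}
Here $\rho=O(r)$, $\ell'=O(1)$ and
\[
H_p(x,t,\vartheta\nabla\rho)\cdot\nabla\rho=\mathcal H'(\vartheta)+O(r)\ge\mathcal H'(\theta-s)-Cr.
\]
So \eqref{E:sigma} holds with $\sigma=Cr/\e$. Put $\mu=(\theta-s)r^2/8$. By \eqref{E:loc} and the bound $|\ell|\le C\e$, we have $\psi+\mu<S$ for $r/2\le|x-y|\le r$ when $\e$ is small.

Apply Lemma \ref{L:2}, with $z(t)=y$, on the intervals $[t_0,2\e]$ and let $t_0\to0^+$. With $\alpha=1/(1+e^{\kappa\e})$, we find
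\[
\Gamma(\e)\le(1-\alpha)\limsup_{t\to0^+}\Gamma(t)+\alpha\,\Gamma(2\e)+2\sigma\e.
\]
Let $\ell_0=\ell(0)=\ell(2\e)=s\e\,\mathcal H'(\theta-s)$. For small $\e$ we have $|\ell_0|<\mu$, and \eqref{E:loc} gives $\limsup_{t\to0^+}\Gamma(t)\le-\ell_0$. Therefore
\[
\Phi_r(\theta,\e)\le-\ell_0+\alpha\max\left\{\ell_0-\mu,\ \Phi_r(\theta+s,2\e)\right\}+Cr\e.
\]
Divide by $\e$ and take upper limits as $\e\to0^+$. Since $\alpha\to\frac12$, \eqref{E:lambda} yields
\[
\lambda(\theta)\le-s\,\mathcal H'(\theta-s)+\lambda(\theta+s)+Cr.
\]
Letting $r\to0^+$ proves \eqref{E:step}.

Finally, add the inequalities \eqref{E:step} with $s=1/k$ and $\theta=j/k$, $j=2,\dots,k-1$. By \eqref{E:lambda},
\[
\lambda(1)\ge\mathcal H(0)-\frac Ck+\frac1k\sum_{j=1}^{k-2}\mathcal H'\Big(\frac jk\Big),
\]
and the right hand side tends to $\mathcal H(1)$ as $k\to+\infty$.
\end{proof}

\begin{lemma}\label{L:4}
Let $(\gamma(t),p(t))$ solve $\dot\gamma=H_p$, $\dot p=-H_x$ on $[0,T]$, and set
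\[
A(t)=\int_0^tL(\gamma,s,\dot\gamma)\,ds,\quad U=\{(x,t):0<t\le T,\ |x-\gamma(t)|<r_0\}.
\]
Assume \eqref{E:alive} with $y=\gamma(0)$, and that $u_h\preceq e^{-S_\gamma/h}$ in $U$, where for some $C_0\ge0$
\begin{equation}\label{E:barrier}
S_\gamma(x,t)=\max\left\{A(t)+p(t)\cdot(x-\gamma(t))-C_0|x-\gamma(t)|^2,\ -C_0t\right\}.
\end{equation}
Then $\phi(\gamma(t),t)=A(t)$ for $0<t\le T$.
\end{lemma}

\begin{proof}
The function $S_\gamma$ satisfies \eqref{E:corner} with $p=p(0)$ and some $C_1\ge C_0$. For $0\le\tau<T$, let $\psi^\tau$ solve
\begin{gather*}
\partial_t\psi^\tau+H(x,t,\nabla\psi^\tau)=0,\\
\psi^\tau(x,\tau)=A(\tau)+p(\tau)\cdot(x-\gamma(\tau))-(C_1+1)|x-\gamma(\tau)|^2.
\end{gather*}
The method of characteristics gives $\delta$ in $(0,T)$ and $r$ in $(0,r_0)$, independent of $\tau$, with the following property. If $\tau^*=\min\{\tau+\delta,T\}$, then $\psi^\tau$ is smooth near the set
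\[
\{(x,t):\tau\le t\le\tau^*,\ |x-\gamma(t)|\le r\},
\]
and the eigenvalues of $\nabla^2\psi^\tau$ are at most $-(2C_1+1)$ there. The curve $(\gamma,p)$ is a characteristic, so $\psi^\tau=A$ and $\nabla\psi^\tau=p$ along $\gamma$. By Taylor's formula,
\begin{equation}\label{E:below}
\psi^\tau\le S_\gamma-\tfrac12|x-\gamma(t)|^2\le\phi-\tfrac12|x-\gamma(t)|^2
\end{equation}
on this set.

Apply Lemma \ref{L:2} to $\psi^\tau$, with $z=\gamma$, $\sigma=0$ and $\mu=r^2/9$. The resulting function $\Gamma^\tau$ is nonpositive and is a convex function of $e^{\kappa t}$ on $(\tau,\tau^*]$. By \eqref{E:below}, $\Gamma^\tau(t)=0$ if and only if $\phi(\gamma(t),t)=A(t)$.

For $\tau=0$ we have $\psi^0(x,t)=\rho(x)-t\left(H(y,0,p(0))+o(1)\right)$ as $(x,t)\to(y,0^+)$. Lemma \ref{L:3} then gives $\limsup_{t\to0^+}\Gamma^0(t)/t\ge0$. On the other hand, convexity and $\Gamma^0\le0$ imply
\[
\Gamma^0(t)\le\frac{e^{\kappa t}-1}{e^{\kappa t'}-1}\,\Gamma^0(t'),\quad\text{when}\ 0<t<t'\le\delta.
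\]
Hence $\Gamma^0=0$, and the conclusion holds on $(0,\delta]$.

Suppose that it holds on $(0,t_1]$, with $\delta\le t_1<T$, and take $\tau=t_1-\delta/2$. Then $\Gamma^\tau$ vanishes on $(\tau,t_1]$. Being nonpositive and convex in $e^{\kappa t}$, it vanishes on $(\tau,\tau^*]$. The conclusion thus extends up to $\min\{t_1+\delta/2,T\}$, and we reach $T$ in finitely many steps.
\end{proof}

We shall use Lemma \ref{L:4} for families defined for all small $h>0$ which satisfy its hypotheses along every sequence. In that case, for each neighborhood $\omega$ of $\gamma(T)$,
\begin{equation}\label{E:lower}
\liminf_{h\to0^+}h\log\|u_h(T)\|_{L^2(\omega)}\ge-A(T).
\end{equation}
Indeed, it suffices to apply the lemma along a sequence which realizes the lower limit.

\section{Proof of Theorem \ref{T:1}}\label{S:proof1}

\begin{proof}
We may assume that $t=T$. We may also assume that $S_0=0$. Indeed, by \eqref{E:conj}, $e^{S_0/h}u_h$ satisfies \eqref{E:ineq} for the operator with Hamiltonian $H(x,t,p+\nabla S_0)$. The new Lagrangian is $L-\nabla S_0\cdot v$ and the new minimal action is $S-S_0$. One recovers \eqref{E:ldp} for $u_h$ by covering $\omega$ with finitely many open subsets of small diameter. Parabolic regularity shows that $u_h$ is in $H^{2,1}(\Rn\times[t_0,T])$ for each $t_0>0$.

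We use the following standard facts from the calculus of variations (see \cite[Chapter 6]{cs}). The function $S$ is continuous for $t>0$. The infimum in \eqref{E:action} is attained, and a minimizer solves Hamilton's equations with momentum $p=L_v$, so that $\dot p=L_x$. If the constraint $\gamma(0)\in K$ is replaced by the initial cost $k\min\{1,\operatorname{dist}(\gamma(0),K)\}$, the resulting value function $S^k$ is bounded and Lipschitz, and $\partial_tS^k+H(x,t,\nabla S^k)=0$ almost everywhere.

\emph{The upper bound.} Let $\psi$ be bounded and Lipschitz, with $q\le0$ almost everywhere, and let $v=e^{\psi/h}u_h$. Then
\[
\frac h2\frac d{dt}\|v\|^2+h^2(a\nabla v,\nabla v)=\int\Big(q+\frac h2\nabla\cdot b\Big)|v|^2\,dx+\re(e^{\psi/h}P_hu_h,v).
\]
By \eqref{E:ineq}, the right hand side is at most $C\sqrt h\,\|v\|^2+\frac12h^2(a\nabla v,\nabla v)$, with $C$ depending on $\psi$. Gronwall's inequality gives
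\begin{equation}\label{E:energy}
\|v(t)\|^2+h\int_0^t(a\nabla v,\nabla v)\,ds\le e^{Ct/\sqrt h}\|v(0)\|^2.
\end{equation}
For $\psi=S^k$ we have $v(0)=f$. The minimizers for $S^k(x,t)$ are bounded in $H^1$ and their initial points approach $K$. By lower semicontinuity of the action, $S^k$ increases to $S$. By Dini's theorem the convergence is locally uniform for $t>0$. Hence
\begin{equation}\label{E:upper}
u_h\preceq e^{-S/h}\quad\text{in}\ \Rn\times(0,T],
\end{equation}
which gives the upper bound in \eqref{E:ldp}.

\emph{Zero momentum.} We claim that \eqref{E:alive} holds at each $y$ in $K$, along every sequence $h\to0^+$. Let $\tau>0$ be small. For a sufficiently small $\eta=\eta(\tau)>0$ there is a smooth $\psi_0\le0$ such that
\[
\psi_0=0\ \text{on}\ B_\tau(y),\quad\psi_0=-\eta\ \text{outside}\ B_{2\tau}(y),\quad\|\psi_0\|_{C^2}\le\tau.
\]
Let $\psi$ and $\widetilde\psi$ solve $\partial_t\psi+H(x,t,\nabla\psi)=0$ with data $\psi_0$ and $0$. The time of smooth existence is bounded below in terms of the $C^2$ norm of the data, so both are in $C_b^\infty(\Rn\times[0,\tau])$. With constants independent of $\tau$, we have $|\nabla\psi|\le C\tau$ and the characteristics have speed at most $C$. Consequently there is a ball $B=B_{C\tau}(y)$ such that
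\begin{equation}\label{E:psi}
\psi(\cdot,\tau)=\widetilde\psi(\cdot,\tau)-\eta\ \text{outside}\ B,\quad\psi(\cdot,\tau)\le-c(y,0)\tau+O(\tau^2)\ \text{on}\ \overline B.
\end{equation}

Keep $\tau$ fixed and let $v=e^{\psi/h}u_h$. As $h\to0^+$, $v(0)$ converges in $L^2$ to $f_0=\mathbf 1_{\{\psi_0=0\}}f$, and $f_0\ne0$ because $y$ is in $K$. For a test function $\zeta$, \eqref{E:conj} with $q=0$ gives
\[
\Big|\frac d{dt}(v,\zeta)\Big|\le C_\zeta\,h^{-\frac12}\left(\|v\|+h\|\nabla v\|\right).
\]
By \eqref{E:energy}, the integral of the right hand side over $[0,h]$ is $O(\sqrt h)$. So $(v(t),\zeta)\to(f_0,\zeta)$ uniformly for $0\le t\le h$, and
\[
\liminf_{h\to0^+}\ \inf_{0\le t\le h}\|v(t)\|\ge\|f_0\|.
\]
Inserting this in \eqref{E:energy} at $t=h$, we get $h\int_0^h\|\nabla v\|^2\,dt\to0$. Hence there are times $t_h$ in $(0,h)$ with
\[
h\|\nabla v(t_h)\|\to0\quad\text{and}\quad\|v(t_h)\|\to\|f_0\|.
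\]
The last part of Lemma \ref{L:1}, with $w=v$, $Z=\Rn\times[0,\tau]$, $t^*=\tau$, $E_h=0$ and $\mu=1$, now shows that $\|v(\tau)\|\ge e^{-o(1/h)}$.

By \eqref{E:psi}, and by \eqref{E:energy} for $\widetilde\psi$, the norm of $v(\tau)$ outside $B$ is at most $e^{-\eta/h+C/\sqrt h}\|f\|$. Thus $\|v(\tau)\|_{L^2(B)}\ge e^{-o(1/h)}$. From \eqref{E:laplace} and \eqref{E:psi}, there is $x_\tau$ in $\overline B$ with
\[
\phi(x_\tau,\tau)\le\psi(x_\tau,\tau)\le-c(y,0)\tau+O(\tau^2).
\]
This proves the claim.

\emph{The lower bound.} Fix $x_0$ in $\omega$ and a closed ball in $\omega$ centered at $x_0$. For large $M$, the function $S(\cdot,T)+M|\cdot-x_0|^2$ attains its minimum over the ball at an interior point $x_1$. Then $S(x_1,T)\le S(x_0,T)$ and, with $p_1=2M(x_0-x_1)$,
\begin{equation}\label{E:touch}
S(x_1+\xi,T)\ge S(x_1,T)+p_1\cdot\xi-M|\xi|^2\quad\text{for small}\ \xi.
\end{equation}
Let $\gamma$ be a minimizer for $S(x_1,T)$, with momentum $p(t)$ and action $A(t)$, so that $A(T)=S(x_1,T)$. The competitor $\gamma(t)+t\xi/T$ shows that
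\[
S(x_1+\xi,T)\le A(T)+p(T)\cdot\xi+C|\xi|^2.
\]
Hence $p_1=p(T)$. Now follow an optimal path to $(\gamma(t)+\xi,t)$ by the curve $\gamma+\xi$. By \eqref{E:touch} and the equation $\dot p=L_x$,
\begin{align*}
S(\gamma(t)+\xi,t)&\ge S(x_1+\xi,T)-\int_t^TL(\gamma+\xi,s,\dot\gamma)\,ds\\
&\ge A(t)+p(t)\cdot\xi-C|\xi|^2,
\end{align*}
for small $\xi$, uniformly in $0<t\le T$. Also $S\ge-t\|c\|_{L^\infty}$.

So $S\ge S_\gamma$ in a tube around $\gamma$, for some $C_0$ in \eqref{E:barrier}. By \eqref{E:upper} and the claim, Lemma \ref{L:4} applies along every sequence, and \eqref{E:lower} gives
\[
\liminf_{h\to0^+}h\log\|u_h(T)\|_{L^2(\omega)}\ge-S(x_1,T)\ge-S(x_0,T).
\]
Since $x_0$ is any point of $\omega$, \eqref{E:ldp} follows.
\end{proof}

\section{Proofs of Theorems \ref{T:2} and \ref{T:3}}\label{S:proof2}

\begin{proof}[Proof of Theorem \ref{T:2}]
Norms are now taken on $\mathcal M$, with the volume of $g(0)$. Let $\chi$ in $C_0^\infty(\mathcal M)$ be equal to one near $\Omega=\{x:d(x,\omega)\le R\}$. Let $\varrho\ge0$ be $1$-Lipschitz for $d$ and vanish on $K$ and outside $\Omega$.

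The section $\chi u$ satisfies \eqref{E:manifold} up to a square integrable source supported where $\varrho=0$. Also $g^{ij}(x,t)\partial_i\varrho\,\partial_j\varrho\le1+Ct$. Using any smooth Hermitian connection, the energy identity for $v=\chi e^{\theta\varrho}u$, $\theta\ge0$, gives
\[
\frac d{dt}\|v\|^2\le\left(2\theta^2(1+Ct)+C\theta+C\right)\|v\|^2+C\|u(t)\|^2_{H^1(\operatorname{supp}\chi)}.
\]
As $v(0)=\chi u(0)$, we obtain the Davies--Gaffney bound
\begin{equation}\label{E:gaffney}
\|\chi e^{\theta\varrho}u(t)\|\le Ce^{\theta^2t+C(\theta t+\theta^2t^2)}.
\end{equation}
With $d_0=d(\omega,K)$, the choices $\varrho=(d_0-d(\cdot,\omega))_+$ and $\theta=d_0/2t$ yield $\|u(t)\|_{L^2(\omega)}\le Ce^{-d_0^2/4t}$.

For the lower bound, fix $x_0$ in $\omega$ with $d_1=d(x_0,K)<R$. It suffices to prove that
\begin{equation}\label{E:goal}
\liminf_{t\to0^+}4t\log\|u(t)\|_{L^2(\omega)}\ge-d_1^2.
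\end{equation}
If $d_1=0$, this is clear because $\|u(0)\|_{L^2(\omega)}>0$. Otherwise, by the compactness of $\Omega$, there is a minimizing geodesic of length $d_1$ from a point $y$ in $K$ to $x_0$. It is an embedded arc, so it lies in a single chart over which the bundle is trivial. Let $\gamma:[0,1]\to\mathcal M$ be an initial piece of it, with constant speed $l$ in $(0,d_1)$ and with $\gamma(1)$ in $\omega$.

In this chart set $u_h(x,t)=u(x,ht)$ for $0\le t\le1$, and
\[
a_h=\left(g^{ij}(x,ht)\right),\quad a=\left(g^{ij}(x,0)\right),\quad b=0,\quad c=0.
\]
Outside a neighborhood of the geodesic we extend the matrices to $\Rn$ with a fixed cutoff. Then $a_h-a=O(h)$, and \eqref{E:ineq} holds near the geodesic with $\e_h=C\sqrt h$. The curve $\gamma$ solves Hamilton's equations with $p=\frac12a^{-1}\dot\gamma$, and $A(t)=l^2t/4$.

Apply \eqref{E:gaffney} at time $ht$ with $\varrho=(d_1-d(\cdot,x_0))_+$, once with $\theta=0$ and once with $\theta=l/2h$. Near $\gamma$ this gives
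\[
u_h\preceq e^{-S/h},\quad S=\max\left\{\tfrac12l\varrho-\tfrac14l^2t,\ 0\right\}.
\]
The piece of the geodesic from $\gamma(t)$ to $x_0$ has length $d_1-lt\ge d_1-l>0$. Add to it the affine displacement which equals $\xi$ at $\gamma(t)$ and $0$ at $x_0$. The first variation formula shows that
\[
d(\gamma(t)+\xi,x_0)\le d_1-lt-\tfrac2l\,p(t)\cdot\xi+C|\xi|^2
\]
for small $\xi$, uniformly in $t$. Hence $S\ge S_\gamma$ in a tube around $\gamma$.

Finally, $u_h(t)\to u(0)$ in $L^2_{\rm loc}$ and $y$ is in $K$. So $\phi(y,t)=0$ for small $t>0$, and \eqref{E:alive} holds. By \eqref{E:lower} with $T=1$, $\liminf_{h\to0^+}h\log\|u(h)\|_{L^2(\omega)}\ge-l^2/4$, which implies \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
Put $h=R^{-2}$ and $u_h(x,t)=u(x/\sqrt h,t)$. Then $|h\partial_tu_h-h^2\Delta u_h|\le Ch|u_h|$. Take $\gamma(t)=t\mathbf e/T$ and $p=\mathbf e/2T$. We have $A(t)=t/4T^2$, and \eqref{E:barrier} with $C_0=0$ becomes
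\[
S_\gamma(x,t)=\left(p\cdot x-|p|^2t\right)_+.
\]

In case (i), the energy inequality, applied first with truncated weights, gives
\[
\|e^{\theta x\cdot\mathbf e}u(t)\|\le Ce^{\theta^2t}\|e^{\theta x\cdot\mathbf e}u(0)\|\le C_k\,e^{\theta^2t+\theta^2/4k}
\]
for all $\theta\ge0$ and $k>0$. Taking $\theta=0$ and $\theta=|p|/\sqrt h$, with $k$ arbitrarily large, we get $u_h\preceq e^{-S_\gamma/h}$. In case (ii), the estimate of \cite{ekpv16} recalled in the introduction holds for all positive values of its parameter. It gives $u_h\preceq e^{-|x|^2/4th}$, and $|x|^2/4t\ge S_\gamma$.

In both cases $u(0)\ne0$, and so $u(t)\ne0$ for small $t$. For such $t$ and each $r>0$, $h^{-n/4}\|u_h(t)\|_{L^2(B_r(0))}\to\|u(t)\|>0$. Thus $\phi(0,t)=0$ and \eqref{E:alive} holds with $y=0$. The theorem is now \eqref{E:lower} with $\omega=B_\e(\mathbf e)$.
\end{proof}

\begin{remark}
Theorem \ref{T:1} gives the exact exponential size of the vorticity in the inviscid limit. Let $v\not\equiv0$ solve the Euler equations in $\R^3\times[0,T]$ and be in $C([0,T],H^s)$ for all $s$. For small viscosity $\nu$, the Navier--Stokes solution $v_\nu$ with the same data exists on $[0,T]$, and $v_\nu-v=O(\nu)$ in $C([0,T],H^s)$ for all $s$ \cite{ma}. Hence $\operatorname{curl}v_\nu$ satisfies \eqref{E:ineq} with $h=\nu$, $a$ the identity, $b=v$, $c=0$ and $\e_h=C\sqrt h$. Therefore
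\[
\lim_{\nu\to0^+}\nu\log\|\operatorname{curl}v_\nu(t)\|_{L^2(\omega)}=-\frac14\inf\int_0^t|\dot\gamma-v(\gamma,s)|^2\,ds,
\]
where $\gamma$ runs over the paths from the support of $\operatorname{curl}v(0)$ to $\omega$.
\end{remark}

\begin{remark}
The curvature tensor of a smooth Ricci flow satisfies \eqref{E:manifold}. If $g(0)$ is complete and not flat, Theorem \ref{T:2} shows that curvature enters each flat region at exactly the Gaussian rate: for every nonempty bounded open set $\omega$,
\[
\lim_{t\to0^+}4t\log\|\mathrm{Rm}(t)\|_{L^2(\omega)}=-d\left(\omega,\operatorname{supp}\mathrm{Rm}(0)\right)^2.
\]
\end{remark}

\end{document}
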